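\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\providecommand{\RR}{\mathbb{R}}
\providecommand{\CC}{\mathbb{C}}
\providecommand{\EE}{\mathbb{E}}
\providecommand{\cE}{\mathcal{E}}
\providecommand{\ii}{\mathrm{i}}
\providecommand{\op}{\mathrm{op}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Linear-size quantum cut sparsifiers from influences on the slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weighted graph on $n$ vertices defines a Laplacian on each slice of the Boolean hypercube, whose quadratic form is a weighted sum of influences of transpositions. Together, these Laplacians make up the Quantum Max-Cut Hamiltonian of the graph. We show that every graph has a reweighted subgraph with $O(n/\epsilon^2)$ edges which approximates all of them within a factor $1 \pm \epsilon$, and that such a subgraph can be found deterministically in polynomial time. This removes the polylogarithmic factors from a bound of Basu, Brakensiek, Kothari and Putterman. The result is optimal, and its restriction to the first slice is the theorem of Batson, Spielman and Srivastava.

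The proof involves the Jucys--Murphy operators, which Filmus used to diagonalize the total influence on the slice. We give these operators arbitrary real weights, and use them to reduce an inequality in dimension $2^n$ to one in dimension at most $n^2$. The reduction also shows that sampling $O(n\log n/\epsilon^2)$ edges by effective resistance suffices, and that every spectral approximation with error $\epsilon$ has error $O(\sqrt\epsilon)$ on all slices. The square root cannot be improved.
\end{abstract}

\section{Introduction} \label{sec:introduction}

Dense graphs can often be replaced by sparse ones. Bencz\'ur and Karger~\cite{BK} showed how to do this while nearly preserving all cuts, and Spielman and Teng~\cite{ST} while nearly preserving the quadratic form of the Laplacian. Batson, Spielman and Srivastava~\cite{BSS} found the correct number of edges: every weighted graph on $n$ vertices has a reweighted subgraph with $O(n/\epsilon^2)$ edges whose Laplacian is within a factor $1\pm\epsilon$ of the original.

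The Laplacian is the first member of a family of operators. A graph with edge weights $w_{ij}$ acts on functions $f\colon\{0,1\}^n\to\RR$ by
\[ H_w f = \sum_{i<j} w_{ij}\bigl(f - f^{(i\;j)}\bigr), \]
where $f^{(i\;j)}$ results from exchanging coordinates $i$ and $j$. This operator preserves every \emph{slice} $\binom{[n]}{k} = \{x \in \{0,1\}^n : \sum_i x_i = k\}$. On the first slice it is the Laplacian of the graph. On the $k$th slice it is the Laplacian of the $k$th \emph{Kikuchi graph} (or \emph{token graph}), and up to sign, the generator of the exclusion process with $k$ particles. On the entire hypercube it is the \emph{Quantum Max-Cut} Hamiltonian $\frac12\sum_{i<j} w_{ij}(I - X_iX_j - Y_iY_j - Z_iZ_j)$.

A \emph{quantum cut sparsifier} is a reweighted subgraph $\tilde w$ satisfying
\[ (1-\epsilon) H_w \preceq H_{\tilde w} \preceq (1+\epsilon) H_w. \]
It thus preserves the energy of every state on $n$ qubits, and every eigenvalue of every Kikuchi Laplacian. The standard constructions pay for the dimension, which is now $2^n$. Basu, Brakensiek, Kothari and Putterman~\cite{BBKP} nevertheless showed that $\tilde O(n/\epsilon^2)$ edges suffice, where $\tilde O$ hides polylogarithmic factors. As far as we know this is the best previous bound, and it leaves open whether quantum cut sparsifiers of linear size exist.

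We show that they do: $O(n/\epsilon^2)$ edges suffice, and they can be found deterministically in polynomial time (Theorem~\ref{thm:main}). This is optimal, since $\Omega(n/\epsilon^2)$ edges can be necessary already for preserving cuts, for all $\epsilon$ between $n^{-1/2}$ and a small constant~\cite{ACKQWZ}. We also show that the sampling algorithm of Spielman and Srivastava~\cite{SS}, with no change other than its constant, produces a quantum cut sparsifier with $O(n\log n/\epsilon^2)$ edges (Theorem~\ref{thm:sampling}).

\medskip

One step of our proof resembles Filmus's analysis of influences on the slice~\cite{Filmus}. He breaks the total influence, which corresponds to the complete graph, into the Jucys--Murphy operators $f \mapsto \sum_{i<\ell} f^{(i\;\ell)}$, and diagonalizes these on all slices at once using a single basis of harmonic polynomials. The computation is possible since at each step there are only two candidates for the eigenvalue. In other words, each operator satisfies a quadratic equation.

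For a general graph there is no common eigenbasis, but the quadratic equation survives, even if the Jucys--Murphy operators are given weights of both signs. Taking the weights from the square root of the Laplacian, we express $H_w$ as a sum of squares minus an explicit error term, for any \emph{signed} graph whose Laplacian is positive semidefinite. The error term is governed by a bilinear form which pairs vectors with antisymmetric $n\times n$ matrices. The space of these has dimension about $n^2/2$, but the relevant trace is only $O(n)$, and the trace is what determines the size of a sparsifier.

The bilinear form cannot be ignored. A subgraph which approximates the Laplacian with error $\epsilon$ can have error $\sqrt\epsilon/2$ on the second slice (Lemma~\ref{lem:example}). We show that this is the worst case up to a constant (Theorem~\ref{thm:spectral}), so that every algorithm for spectral sparsification also produces quantum cut sparsifiers, at the price of squaring $\epsilon$.

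All our results extend to an alphabet of size $q$, with $O(q^2n/\epsilon^2)$ edges (Theorem~\ref{thm:alphabet}). We do not know whether the dependence on $q$ can be removed. We have made no attempt to optimize constants.

\paragraph{Related work} The closest work is~\cite{BBKP}, which relies on spectral comparison inequalities for the interchange process. Such inequalities go back to the octopus inequality of Caputo, Liggett and Richthammer~\cite{CLR}; see also Alon and Kozma~\cite{AK} and Alon~\cite{Alon}. Our Lemma~\ref{lem:square} is a version of the octopus inequality for weights of arbitrary signs. The relation on three coordinates from which it follows is well known, and underlies the semidefinite hierarchies for Quantum Max-Cut of Takahashi et al.~\cite{Takahashi} and Watts et al.~\cite{Watts}. The basis of~\cite{Filmus} was also constructed by Srinivasan~\cite{Srinivasan}.

The edges themselves are chosen using a theorem of Cohen, Nelson and Woodruff~\cite{CNW}, a version of~\cite{BSS} in which the trace replaces the dimension. Treating square roots of density matrices as Euclidean vectors is a standard device in quantum information, and the estimate we need for it is due to Araki and Yamagami~\cite{AY}. The commutator appearing in Lemma~\ref{lem:commutator} is the one defining the skew information of Wigner and Yanase~\cite{WY}.

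\paragraph{Synopsis} Section~\ref{sec:influences} defines weighted influences. The sum of squares formula is proved in Section~\ref{sec:squares}, and Section~\ref{sec:euclidean} supplies a rough estimate for handling its error term. These are combined in Section~\ref{sec:criterion} into a criterion for approximation on all slices. We construct the sparsifiers in Section~\ref{sec:sparsifiers}, consider arbitrary spectral approximations in Section~\ref{sec:spectral}, and treat larger alphabets in Section~\ref{sec:alphabets}.

\paragraph{Notation} Throughout, $n\ge2$ and $[n]=\{1,\ldots,n\}$. Functions on the hypercube have the inner product $\langle f,g\rangle=\sum_x f(x)g(x)$. For matrices, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the Frobenius inner product and norm, and $\|\cdot\|_\op$ is the operator norm. We write $A\preceq B$ if $B-A$ is positive semidefinite. For real symmetric matrices, this relation is the same over $\RR$ and over $\CC$. Running times count arithmetic operations on real numbers.

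\section{Weighted influences} \label{sec:influences}

We treat all slices together by working with functions on the entire hypercube. Since our operators preserve the slices, an inequality between them holds on the hypercube iff it holds on every slice.

\begin{definition} \label{def:influence}
For $i,j\in[n]$ and $f\colon\{0,1\}^n\to\RR$, let $h_{ij}f=f-f^{(i\;j)}$; in particular, $h_{ii}=0$. The operator $h_{ij}$ is symmetric and satisfies $h_{ij}^2=2h_{ij}$. The \emph{influence} of the pair $i,j$ is
\[ \Inf_{ij}[f]=\tfrac12\|h_{ij}f\|^2=\langle f,h_{ij}f\rangle. \]
\end{definition}

We will need to subtract one graph from another, and so we allow negative weights.

\begin{definition} \label{def:graph}
A \emph{signed graph} is a collection of real numbers $m_{ij}=m_{ji}$, indexed by the pairs of distinct elements of $[n]$. Its \emph{edges} are the pairs with $m_{ij}\ne0$. It is a \emph{graph} if all $m_{ij}\ge0$. Its \emph{Laplacian} is the symmetric $n\times n$ matrix $L_m$ given by
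\[ u^TL_mu=\sum_{i<j}m_{ij}(u_i-u_j)^2, \]
and its \emph{Hamiltonian} is $H_m=\sum_{i<j}m_{ij}h_{ij}$.

A graph $\tilde w$ is an \emph{$\epsilon$-sparsifier} of a graph $w$ if all its edges are edges of $w$, and
\[ (1-\epsilon)H_w\preceq H_{\tilde w}\preceq(1+\epsilon)H_w. \]
\end{definition}

The following lemma is the only place in which we use that the alphabet is binary.

\begin{lemma} \label{lem:three}
Let $i,j,z\in[n]$ be distinct. Then
\[ h_{iz}h_{jz}+h_{jz}h_{iz}=h_{iz}+h_{jz}-h_{ij}. \]
Moreover, $\|h_{ij}f\|\le\|h_{iz}f\|+\|h_{jz}f\|$ for every $f$.
\end{lemma}
\begin{proof}
Split the hypercube into orbits under permutations of the coordinates $i,j,z$. Each orbit has one point or three. On orbits with one point, all three operators vanish. In an orbit with three points, label each point by the coordinate among $i,j,z$ whose value differs from the other two. On this orbit $h_{st}=b_{st}b_{st}^T$ for $s,t\in\{i,j,z\}$, where $b_{st}=e_s-e_t$. Since $b_{iz}^Tb_{jz}=1$, we have $h_{iz}h_{jz}=b_{iz}b_{jz}^T$, and the identity follows by expanding $h_{ij}=(b_{iz}-b_{jz})(b_{iz}-b_{jz})^T$.

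For $s\in\{i,j,z\}$, let $y_s$ list the values of $f$ at the points labelled $s$, one for each orbit with three points. Then $\|h_{st}f\|=\sqrt2\|y_s-y_t\|$, which implies the inequality.
\end{proof}

\section{Weighted Jucys--Murphy operators} \label{sec:squares}

In this section we write the Hamiltonian as a sum of squares, up to an error term.

For comparison with the unweighted case, let $J_\ell=\sum_{i<\ell}h_{i\ell}$, and consider the basis $\chi_B$ of~\cite{Filmus}, which is indexed by certain sets $B\subseteq[n]$. Put $s=|B\cap[\ell-1]|$. The formulas in~\cite[Section~5]{Filmus} show that $\chi_B$ is an eigenvector of $J_\ell$, with eigenvalue $s$ if $\ell\notin B$ and $\ell-s$ if $\ell\in B$, and an eigenvector of $\sum_{i<j<\ell}h_{ij}$, with eigenvalue $s(\ell-s)$. Consequently
\begin{equation} \label{eq:quadratic}
J_\ell^2=\ell J_\ell-\sum_{i<j<\ell}h_{ij}.
\end{equation}
The case $\ell=3$ is the identity of Lemma~\ref{lem:three}, and this case suffices to extend~\eqref{eq:quadratic} to arbitrary weights.

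\begin{definition} \label{def:jm}
For $z\in[n]$ and $a\in\RR^n$, the \emph{weighted Jucys--Murphy operator} is $J_z(a)=\sum_{i\ne z}a_ih_{iz}$.
\end{definition}

\begin{lemma} \label{lem:square}
If $\sum_ia_i=0$ then for every $z\in[n]$,
\[ -\sum_{i<j}a_ia_jh_{ij}=J_z(a)^2-\sum_ia_i^2h_{iz}. \]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:three},
\[ J_z(a)^2=2\sum_{i\ne z}a_i^2h_{iz}+\sum_{\substack{i<j\\ i,j\ne z}}a_ia_j(h_{iz}+h_{jz}-h_{ij}). \]
The coefficient of $h_{iz}$ on the right is $2a_i^2+a_i\sum_{j\ne i,z}a_j=a_i^2-a_ia_z$. For $i,j\ne z$, the coefficient of $h_{ij}$ is $-a_ia_j$.
\end{proof}

Equation~\eqref{eq:quadratic} is the case $z=\ell$, $a=(1,\ldots,1,1-\ell,0,\ldots,0)$. If $a_i\ge0$ for all $i\ne z$ then the left-hand side in the lemma is positive semidefinite, by the octopus inequality~\cite{CLR}. We will not use this, since our weights have both signs.

Every factorization of the Laplacian now yields a formula for the Hamiltonian. We use the symmetric one.

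\begin{theorem} \label{thm:sos}
Let $v$ be a signed graph such that $L_v\succeq0$, and let $R=L_v^{1/2}$ have rows $R_1,\ldots,R_n$. Then
\[ H_v=\sum_{z=1}^nJ_z(R_z)^2-2\sum_{i<j}R_{ij}^2h_{ij}. \]
In particular, $\langle f,H_vf\rangle\ge-2\sum_{i<j}R_{ij}^2\Inf_{ij}[f]$ for every $f$.
\end{theorem}
\begin{proof}
The matrices $R$ and $L_v$ have the same kernel, which contains the constant vector, and so each row of $R$ sums to zero. For $i\ne j$ we have $v_{ij}=-(L_v)_{ij}=-\sum_zR_{zi}R_{zj}$. Apply Lemma~\ref{lem:square} to $z$ and $a=R_z$, and sum over $z$.
\end{proof}

\section{Euclidean model for influences} \label{sec:euclidean}

The error term in Theorem~\ref{thm:sos} is a non-negative combination of influences. We estimate it by replacing the influences with squared Euclidean distances. This loses a constant factor, which we can afford since the error term will end up being multiplied by $\epsilon$.

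We start with the inequality of Araki and Yamagami~\cite{AY}, whose proof we include for completeness.

\begin{lemma} \label{lem:ay}
If $X,Y$ are real matrices of the same dimensions then $\|(XX^T)^{1/2}-(YY^T)^{1/2}\|\le\sqrt2\|X-Y\|$.
\end{lemma}
\begin{proof}
Let $A,B$ be symmetric matrices with eigenvalues $\alpha_s,\beta_t$ and orthonormal eigenbases $a_s,b_t$. For any function $\varphi$,
\[ \|\varphi(A)-\varphi(B)\|^2=\sum_{s,t}(\varphi(\alpha_s)-\varphi(\beta_t))^2\langle a_s,b_t\rangle^2. \]
Comparing the absolute value function with the identity gives $\bigl\||A|-|B|\bigr\|\le\|A-B\|$. Now take $A=\left(\begin{smallmatrix}0&X\\X^T&0\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}0&Y\\Y^T&0\end{smallmatrix}\right)$. The top left blocks of $|A|$ and $|B|$ are $(XX^T)^{1/2}$ and $(YY^T)^{1/2}$, and $\|A-B\|=\sqrt2\|X-Y\|$.
\end{proof}

\begin{lemma} \label{lem:euclidean}
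For every $f\colon\{0,1\}^n\to\RR$ there are points $y_1,\ldots,y_n$ in a Euclidean space such that for all $i\ne j$,
\[ \tfrac19\Inf_{ij}[f]\le\|y_i-y_j\|^2\le20\Inf_{ij}[f]. \]
\end{lemma}
\begin{proof}
Let $d_{ij}=\|h_{ij}f\|$. These numbers satisfy the triangle inequality by Lemma~\ref{lem:three}. It suffices to prove the claim with $d_{ij}^2$ in place of $\Inf_{ij}[f]$, and then rescale.

Put $\rho_i=\min_{j\ne i}d_{ij}$, and take a minimum spanning tree of the complete graph with lengths $d_{ij}$. Every vertex $i$ has a tree neighbor $\nu(i)$ at distance $\rho_i$. Indeed, if $d_{ij}=\rho_i$ and the first edge on the tree path from $i$ to $j$ were longer than $\rho_i$, then replacing it with $ij$ would shorten the tree. Let $[n]=A\cup B$ be the bipartition of the tree, and write $\{i,\nu(i)\}=\{\alpha(i),\beta(i)\}$, where $\alpha(i)\in A$ and $\beta(i)\in B$.

For $j\in B$, arrange the values of $f$ in a matrix $T_j$. The rows are indexed by pairs $(x_A,c)\in\{0,1\}^A\times\{0,1\}$, the columns are indexed by $x_{B\setminus\{j\}}$, and the entry is the value of $f$ at the point having these coordinates and $x_j=c$. Let $S_j=(T_jT_j^T)^{1/2}$. The index set of $S_j$ doesn't depend on $j$. We claim that for $j,l\in B$ and $z\in A$,
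\begin{equation} \label{eq:sandwich}
\tfrac12|d_{zj}-d_{zl}|\le\|S_j-S_l\|\le\sqrt2\,d_{jl}.
\end{equation}

For the upper bound, let $T'$ be formed from $f^{(j\;l)}$ in the way that $T_j$ is formed from $f$. Then $\|T_j-T'\|=d_{jl}$. The matrix $T'$ differs from $T_l$ only in the names of the columns, and so $(T'T'^T)^{1/2}=S_l$. The bound now follows from Lemma~\ref{lem:ay}.

For the lower bound, let $Q$ be the identity matrix minus the permutation matrix which exchanges $x_z$ with $c$ in the row index. The entries of $QT_j$ are the values of $h_{zj}f$, and so
\[ \|QS_j\|^2=\tr(QT_jT_j^TQ^T)=d_{zj}^2. \]
Similarly, $\|QS_l\|=d_{zl}$. Since $\|Q\|_\op\le2$, this completes the proof of~\eqref{eq:sandwich}.

Define $y_i=(S_{\beta(i)},\rho_ie_i)$, where $e_1,\ldots,e_n$ is the standard basis of $\RR^n$. Fix $i\ne j$ and let $\Delta=\|S_{\beta(i)}-S_{\beta(j)}\|$, so that
\[ \|y_i-y_j\|^2=\Delta^2+\rho_i^2+\rho_j^2. \]
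Since $\rho_i,\rho_j\le d_{ij}$, we have $d_{\beta(i)\beta(j)}\le3d_{ij}$. Hence~\eqref{eq:sandwich} gives $\|y_i-y_j\|^2\le(18+2)d_{ij}^2$. In the other direction, \eqref{eq:sandwich} with $z=\alpha(i)$ gives $d_{\alpha(i)\beta(j)}\le\rho_i+2\Delta$. Therefore
\[ d_{ij}\le d_{i\alpha(i)}+d_{\alpha(i)\beta(j)}+d_{\beta(j)j}\le2\Delta+2\rho_i+\rho_j\le3\|y_i-y_j\|, \]
where the last step is the Cauchy--Schwarz inequality.
\end{proof}

\section{Approximation criterion} \label{sec:criterion}

Throughout this section and the next two, $w$ is a fixed graph. Our goal here is a condition on a signed graph $m$, involving only $n\times n$ matrices, which guarantees that $H_m$ is small compared to $H_w$.

\begin{definition} \label{def:small}
The \emph{energy} of a vector $u\in\RR^n$ is $\cE(u)=u^TL_wu$. The energy of a real $n\times n$ matrix $F$ is $\cE(F)=\tr(F^TL_wF)$, the sum of the energies of its columns.

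Let $\delta>0$. A signed graph $m$ is \emph{$\delta$-small} if for every $u\in\RR^n$ and every antisymmetric $F$,
\begin{align}
\Bigl|\sum_{i<j}m_{ij}(u_i-u_j)^2\Bigr|&\le\delta\,\cE(u), \label{eq:small1}\\
\Bigl|\sum_{i<j}m_{ij}(u_i-u_j)F_{ij}\Bigr|&\le\delta\sqrt{\cE(u)\cE(F)}. \label{eq:small2}
\end{align}
\end{definition}

When $m=\tilde w-w$, condition~\eqref{eq:small1} is the usual notion of spectral approximation. Condition~\eqref{eq:small2} is on the same scale, as the following lemma shows.

\begin{lemma} \label{lem:antisymmetric}
If $F$ is antisymmetric then $\sum_{i<j}w_{ij}F_{ij}^2\le\frac12\cE(F)$.
\end{lemma}
\begin{proof}
Since $F_{jj}=0$, the edges at $j$ contribute $\sum_{i\ne j}w_{ij}F_{ij}^2$ to the energy of column $j$. Summing over $j$ counts each edge twice.
\end{proof}

We now show that the two conditions control the error term of Theorem~\ref{thm:sos}, at least on vectors.

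\begin{lemma} \label{lem:commutator}
Let $m$ be $\delta$-small, and let $v=w\pm m/(2\delta)$, with either sign. Then $L_v\succeq\frac12L_w$, and $R=L_v^{1/2}$ satisfies
\[ 2\sum_{i<j}R_{ij}^2(u_i-u_j)^2\le6\,\cE(u) \quad\text{for all } u\in\RR^n. \]
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq:small1}. For the second, let $U=\diag(u)$ and $Y=RU-UR$. The quantity we wish to bound is $\|Y\|^2$. Notice that $RY+YR=L_vU-UL_v$. This matrix has zero diagonal, and its other entries are $v_{ij}(u_i-u_j)$.

We construct an antisymmetric solution $F$ of the equation $RF+FR=Y$. In an orthonormal eigenbasis of $R$, with eigenvalues $\lambda_s\ge0$, we have $Y_{st}=(\lambda_s-\lambda_t)U_{st}$. In this basis, put $F_{st}=Y_{st}/(\lambda_s+\lambda_t)$, or $F_{st}=0$ if $\lambda_s=\lambda_t=0$. Then $F$ is antisymmetric and solves the equation, and
\[ \cE(F)\le2\tr(F^TL_vF)=\sum_{s,t}(\lambda_s^2+\lambda_t^2)F_{st}^2\le\|Y\|^2. \]
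Returning to the standard basis,
\[ \|Y\|^2=\langle Y,RF+FR\rangle=\langle RY+YR,F\rangle=2\sum_{i<j}v_{ij}(u_i-u_j)F_{ij}. \]
We bound the contribution of $w$ using the Cauchy--Schwarz inequality and Lemma~\ref{lem:antisymmetric}, and that of $m$ using~\eqref{eq:small2}. This gives
\[ \|Y\|^2\le(\sqrt2+1)\sqrt{\cE(u)\cE(F)}\le(\sqrt2+1)\sqrt{\cE(u)}\,\|Y\|. \]
The lemma follows since $(\sqrt2+1)^2<6$.
\end{proof}

We are ready to prove the criterion.

\begin{theorem} \label{thm:criterion}
Let $K=2162$. If $m$ is $\delta$-small then $-K\delta H_w\preceq H_m\preceq K\delta H_w$.
\end{theorem}
\begin{proof}
Let $v$ and $R$ be as in Lemma~\ref{lem:commutator}. Given $f$, let $y_1,\ldots,y_n$ be the points given by Lemma~\ref{lem:euclidean}. Applying Lemma~\ref{lem:commutator} to each coordinate of these points,
\[ 2\sum_{i<j}R_{ij}^2\Inf_{ij}[f]\le9\cdot2\sum_{i<j}R_{ij}^2\|y_i-y_j\|^2\le54\sum_{i<j}w_{ij}\|y_i-y_j\|^2\le1080\langle f,H_wf\rangle. \]
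Theorem~\ref{thm:sos} therefore shows that
\[ H_w\pm\frac1{2\delta}H_m=H_v\succeq-1080H_w. \]
Since this holds for both signs, the proof is complete.
\end{proof}

\section{Sparsification theorem} \label{sec:sparsifiers}

It remains to find a sparse $\tilde w$ for which $\tilde w-w$ is small. We encode both conditions of Definition~\ref{def:small} by assigning a single vector to each edge.

Recall that the \emph{effective resistance} $r_e$ of an edge $e=ij$ is the least number such that $(u_i-u_j)^2\le r_e\cE(u)$ for all $u$. If $w$ is connected then $\sum_ew_er_e=n-1$ (see for example~\cite{SS}).

\begin{lemma} \label{lem:vectors}
Suppose that $w$ is connected. We can compute in polynomial time vectors $\xi_e\in\RR^N$, one for each edge, where $N\le n^2$, having the following properties:
\begin{enumerate}
\item[(a)] $\sum_e\xi_e\xi_e^T\preceq I$.
\item[(b)] $\|\xi_e\|^2\le w_er_e$ for every edge $e$.
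\item[(c)] If $\eta>0$ and $\|\sum_e(s_e-1)\xi_e\xi_e^T\|_\op\le\eta$, then the signed graph $m_e=(s_e-1)w_e$ is $\frac32\eta$-small.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the space of pairs $(u,F)$, where $\sum_iu_i=0$ and $F$ is antisymmetric. Its dimension is $N=n-1+\binom n2$. The quadratic form $\cE(u)+\cE(F)$ is positive definite on this space. Indeed, by connectivity only constant vectors have zero energy, and every column of $F$ has a zero entry. We use this form as the squared norm, and identify the space with $\RR^N$ by choosing an orthonormal basis.

For an edge $e=ij$ with $i<j$, define $\xi_e$ by
\[ \langle\xi_e,(u,F)\rangle=\sqrt{2w_e/3}\,(u_i-u_j+F_{ij}). \]
Since $(a+b)^2\le\frac32(a^2+2b^2)$,
\begin{equation} \label{eq:xi}
\langle\xi_e,(u,F)\rangle^2\le w_e\bigl((u_i-u_j)^2+2F_{ij}^2\bigr).
\end{equation}
Summing over the edges and using Lemma~\ref{lem:antisymmetric} proves~(a).

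The definition of $r_e$, applied to columns $j$ and $i$ of $F$, gives
\[ 2F_{ij}^2=(F_{ij}-F_{jj})^2+(F_{ii}-F_{ji})^2\le r_e\cE(F). \]
Hence the right-hand side of~\eqref{eq:xi} is at most $w_er_e(\cE(u)+\cE(F))$, proving~(b).

Finally, put $\delta=\frac32\eta$. The assumption in~(c) states that
\[ \Bigl|\sum_{i<j}m_{ij}(u_i-u_j+F_{ij})^2\Bigr|\le\delta\bigl(\cE(u)+\cE(F)\bigr). \]
This holds for all $u\in\RR^n$, since neither side changes when a constant is added to $u$. Taking $F=0$ gives~\eqref{eq:small1}. Subtracting the sums corresponding to $(tu,F/t)$ and $(tu,-F/t)$ gives
\[ \Bigl|\sum_{i<j}m_{ij}(u_i-u_j)F_{ij}\Bigr|\le\frac\delta2\bigl(t^2\cE(u)+t^{-2}\cE(F)\bigr), \]
and we obtain~\eqref{eq:small2} by taking the infimum over $t>0$.
\end{proof}

The dimension $N$ is too large for applying~\cite{BSS} directly. We use instead the row selection theorem of Cohen, Nelson and Woodruff~\cite{CNW}.

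\begin{proposition} \label{pro:cnw}
Let $\xi_1,\ldots,\xi_M\in\RR^N$ satisfy $\sum_e\xi_e\xi_e^T\preceq I$ and $\sum_e\|\xi_e\|^2\le r$, where $r\ge1$. For every $\eta\in(0,1)$ there are $s_1,\ldots,s_M\ge0$, of which $O(r/\eta^2)$ are non-zero, such that
\[ \Bigl\|\sum_e(s_e-1)\xi_e\xi_e^T\Bigr\|_\op\le\eta. \]
They can be found deterministically in polynomial time.
\end{proposition}

Our main theorem follows.

\begin{theorem} \label{thm:main}
For every $\epsilon\in(0,1)$, every graph on $n$ vertices has an $\epsilon$-sparsifier with $O(n/\epsilon^2)$ edges. It can be found deterministically in polynomial time.
\end{theorem}
\begin{proof}
We can assume that $w$ is connected, since $H_w$ is the sum of the Hamiltonians of the components, and we can sparsify each of them separately. The vectors of Lemma~\ref{lem:vectors} satisfy $\sum_e\|\xi_e\|^2\le n-1$. Apply Proposition~\ref{pro:cnw} with $r=n-1$ and $\eta=2\epsilon/(3K)$, and let $\tilde w_e=s_ew_e$. The graph $\tilde w$ has $O(n/\epsilon^2)$ edges, and $\tilde w-w$ is $(\epsilon/K)$-small by Lemma~\ref{lem:vectors}(c). Theorem~\ref{thm:criterion} shows that $-\epsilon H_w\preceq H_{\tilde w}-H_w\preceq\epsilon H_w$.
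\end{proof}

If we allow one logarithmic factor then the vectors $\xi_e$ need not be computed at all.

\begin{theorem} \label{thm:sampling}
There is a constant $C$ such that the following holds. Let $w$ be connected, let $\epsilon\in(0,1)$, and suppose that
\[ \min(1,Cw_er_e\epsilon^{-2}\log n)\le p_e\le1 \]
for every edge $e$. Keep each edge $e$ independently with probability $p_e$, giving it the weight $w_e/p_e$. The result is an $\epsilon$-sparsifier of $w$ with probability at least $1-1/n$.
\end{theorem}
\begin{proof}
Let $s_e=1/p_e$ if $e$ is kept, and $s_e=0$ otherwise. The matrices $X_e=(s_e-1)\xi_e\xi_e^T$ are independent with mean zero, and $X_e=0$ if $p_e=1$. Put $\beta=\epsilon^2/(C\log n)$. If $p_e<1$ then $\|\xi_e\|^2/p_e\le\beta$ by Lemma~\ref{lem:vectors}(b). Hence $\|X_e\|_\op\le\beta$ and $\sum_e\EE[X_e^2]\preceq\beta\sum_e\xi_e\xi_e^T\preceq\beta I$. Under these two bounds, the matrix Bernstein inequality~\cite{Tropp} gives
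\[ \Pr\Bigl[\Bigl\|\sum_eX_e\Bigr\|_\op>\eta\Bigr]\le2N\exp\Bigl(-\frac{\eta^2/2}{\beta+\beta\eta/3}\Bigr). \]
For $\eta=2\epsilon/(3K)$ and large enough $C$, this is at most $1/n$. We conclude as in Theorem~\ref{thm:main}.
\end{proof}

When the probabilities $p_e$ are within a constant factor of their lower bounds, the expected number of edges is $O(n\log n/\epsilon^2)$. Such probabilities can be computed in nearly linear time~\cite{SS}.

\section{Spectral approximations} \label{sec:spectral}

In this section we determine what can be deduced from spectral approximation alone. We start with an example, expressible in terms of the two basis elements of degree two in four variables constructed in~\cite{Filmus}.

\begin{lemma} \label{lem:example}
For every $\epsilon\in(0,1)$ there are a graph $w$ on four vertices, a reweighted subgraph $\tilde w$ and a function $f$ such that $(1-\epsilon)L_w\preceq L_{\tilde w}\preceq(1+\epsilon)L_w$, while
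\[ \langle f,H_{\tilde w}f\rangle\ge\bigl(1+\tfrac12\sqrt\epsilon\bigr)\langle f,H_wf\rangle>0. \]
\end{lemma}
\begin{proof}
Let $w_{12}=w_{34}=1/\epsilon$, and give the other four edges weight $1$. To form $\tilde w$, delete the edges $14,23$ and double the edges $13,24$. Then $u^T(L_{\tilde w}-L_w)u=-2(u_1-u_2)(u_3-u_4)$, whose magnitude is at most $\epsilon\,\cE(u)$.

Consider the following functions on the slice $\binom{[4]}{2}$, extended by zero:
\[ g_2=\tfrac12(x_1-x_2)(x_3-x_4),\quad g_3=\tfrac12(x_1-x_3)(x_2-x_4),\quad g_4=\tfrac12(x_1-x_4)(x_2-x_3). \]
They are unit vectors and $g_2=g_3-g_4$, so they span a plane and $\langle g_3,g_4\rangle=\frac12$. On this plane, the transposition $(i\;j)$ acts as the reflection negating the function divisible by $x_i-x_j$. Let $t=\sqrt\epsilon$ and $f=g_3+g_4+tg_2$, which is $\frac12(\chi_{3,4}+t\chi_{2,4})$ in the notation of~\cite{Filmus}. Its inner products with $g_2,g_3,g_4$ are $t$, $\frac{3+t}2$, $\frac{3-t}2$. Hence
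\[ \Inf_{12}[f]=\Inf_{34}[f]=2t^2,\quad \Inf_{13}[f]=\Inf_{24}[f]=\frac{(3+t)^2}2,\quad \Inf_{14}[f]=\Inf_{23}[f]=\frac{(3-t)^2}2. \]
It follows that $\langle f,H_wf\rangle=22+2t^2\le24$ and $\langle f,(H_{\tilde w}-H_w)f\rangle=12t$.
\end{proof}

The matching upper bound uses Landau's classical argument, which bounds a first derivative by the geometric mean of bounds on the function and on its second derivative.

\begin{theorem} \label{thm:spectral}
Let $\epsilon\in(0,1)$, and let $w,\tilde w$ be any two graphs satisfying $(1-\epsilon)L_w\preceq L_{\tilde w}\preceq(1+\epsilon)L_w$. Then
\[ (1-5K\sqrt\epsilon)H_w\preceq H_{\tilde w}\preceq(1+5K\sqrt\epsilon)H_w. \]
\end{theorem}
\begin{proof}
Let $m=\tilde w-w$. By Theorem~\ref{thm:criterion}, it suffices to show that $m$ is $5\sqrt\epsilon$-small. Condition~\eqref{eq:small1} is immediate, so fix $u\in\RR^n$ and consider~\eqref{eq:small2}.

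For $\zeta\in\CC^n$, let $\cE(\zeta)=\zeta^*L_w\zeta$, and define
\[ V(\zeta)=\sum_{i<j}(w_{ij}+|m_{ij}|)(u_i-u_j)^2|\zeta_i||\zeta_j|,\qquad g(\theta)=\sum_{i<j}m_{ij}\bigl|e^{\ii\theta u_i}\zeta_i-e^{\ii\theta u_j}\zeta_j\bigr|^2. \]
Expanding the squares and differentiating, we find that
\[ g'(0)=2\sum_{i<j}m_{ij}(u_i-u_j)\operatorname{Im}(\zeta_i\bar\zeta_j),\qquad |g''(\theta)|\le2V(\zeta). \]
The assumption on the Laplacians, together with the bound
\[ \bigl|e^{\ii\theta u_i}\zeta_i-e^{\ii\theta u_j}\zeta_j\bigr|\le|\zeta_i-\zeta_j|+|\theta|\,|u_i-u_j|\min(|\zeta_i|,|\zeta_j|), \]
shows that $|g(\theta)|\le2\epsilon\,\cE(\zeta)+2\epsilon\theta^2V(\zeta)$. By Taylor's theorem, for every $\theta>0$,
\[ 2\theta|g'(0)|\le|g(\theta)|+|g(-\theta)|+2\theta^2V(\zeta)\le4\epsilon\,\cE(\zeta)+6\theta^2V(\zeta). \]
Optimizing over $\theta$, we deduce that
\begin{equation} \label{eq:landau}
\Bigl|\sum_{i<j}m_{ij}(u_i-u_j)\operatorname{Im}(\zeta_i\bar\zeta_j)\Bigr|\le\sqrt{6\epsilon\,\cE(\zeta)V(\zeta)}.
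\end{equation}

Now let $F$ be antisymmetric. The matrix $\ii F$ is Hermitian, and so $\ii F=\sum_s\sigma_s\zeta^s(\zeta^s)^*$ for some real numbers $\sigma_s$ and orthonormal basis $\zeta^1,\ldots,\zeta^n$. In these terms,
\[ F_{ij}=\sum_s\sigma_s\operatorname{Im}(\zeta^s_i\bar\zeta^s_j),\qquad \cE(F)=\sum_s\sigma_s^2\cE(\zeta^s). \]
Since $\sum_s|\zeta^s_i||\zeta^s_j|\le1$ and $w_{ij}+|m_{ij}|\le2w_{ij}+\tilde w_{ij}$, we have $\sum_sV(\zeta^s)\le4\cE(u)$. Applying~\eqref{eq:landau} to each $\zeta^s$ and then the Cauchy--Schwarz inequality,
\[ \Bigl|\sum_{i<j}m_{ij}(u_i-u_j)F_{ij}\Bigr|\le\sum_s|\sigma_s|\sqrt{6\epsilon\,\cE(\zeta^s)V(\zeta^s)}\le\sqrt{24\epsilon\,\cE(u)\cE(F)}. \qedhere \]
\end{proof}

\section{Larger alphabets} \label{sec:alphabets}

The definitions of Section~\ref{sec:influences} make sense for functions on $[q]^n$, where $q\ge2$. The operator $H_w$ then describes the exclusion process with $q$ colors, or a system of $n$ qudits. The identity of Lemma~\ref{lem:three} fails when $q\ge3$, and the following lemma serves as a substitute.

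\begin{lemma} \label{lem:alphabet}
Let $f\colon[q]^n\to\RR$. The numbers $\|h_{ij}f\|$ satisfy the triangle inequality. Moreover, if $\sum_ia_i=0$ then for every $z\in[n]$,
\[ -\sum_{i<j}a_ia_j\Inf_{ij}[f]\ge-\frac q2\sum_ia_i^2\Inf_{iz}[f]. \]
\end{lemma}
\begin{proof}
Given three coordinates, decompose the space of functions orthogonally into irreducible representations of the group $S_3$ permuting them. On the trivial and sign representations, the three norms $\|h_{ij}f\|$ are equal. On the standard representation they are Euclidean distances, as in Lemma~\ref{lem:three}. The triangle inequality thus holds in each summand, and so in the orthogonal sum.

For the second claim, let $\tau_{ij}=I-h_{ij}$ and $f_i=h_{iz}f$. Suppose that $i,j,z$ are distinct. The two $3$-cycles on these coordinates act by mutually transposed matrices, and so $\langle f,\pi f\rangle$ has the same value $\gamma$ for both cycles $\pi$. Using $\tau_{ij}h_{jz}=h_{iz}\tau_{ij}$ for the second formula, we obtain
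\begin{align*}
\langle f_i,f_j\rangle&=\|f\|^2-\langle f,\tau_{iz}f\rangle-\langle f,\tau_{jz}f\rangle+\gamma,\\
\tfrac12\langle f_i,\tau_{ij}f_j\rangle&=\langle f,h_{iz}\tau_{ij}f\rangle=\langle f,\tau_{ij}f\rangle-\gamma.
\end{align*}
The sum of the two expressions is $\Inf_{iz}[f]+\Inf_{jz}[f]-\Inf_{ij}[f]$.

For $c,d\in[q]$, let $E^i_{cd}$ be the matrix unit $e_ce_d^T$ acting on coordinate $i$. The sum $\sum_{c,d}(E^i_{cd})^TE^j_{cd}$ equals $\tau_{ij}$ if $i\ne j$, and $qI$ if $i=j$. Let $\phi_i$ be the concatenation of $f_i$ and the $q^2$ vectors $E^i_{cd}f_i/\sqrt2$. Recalling that $\|f_i\|^2=2\Inf_{iz}[f]$ and $f_z=0$, we see that for all $i,j\in[n]$,
\[ \langle\phi_i,\phi_j\rangle=\Inf_{iz}[f]+\Inf_{jz}[f]-\Inf_{ij}[f]+q\,\mathbf 1_{i=j}\Inf_{iz}[f]. \]
Since the $a_i$ sum to zero,
\[ 0\le\Bigl\|\sum_ia_i\phi_i\Bigr\|^2=-2\sum_{i<j}a_ia_j\Inf_{ij}[f]+q\sum_ia_i^2\Inf_{iz}[f]. \qedhere \]
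\end{proof}

\begin{theorem} \label{thm:alphabet}
For functions on $[q]^n$, Theorems~\ref{thm:criterion} and~\ref{thm:spectral} hold with $K=2+1080q$, Theorem~\ref{thm:main} holds with $O(q^2n/\epsilon^2)$ edges, and Theorem~\ref{thm:sampling} holds with $C=O(q^2)$.
\end{theorem}
\begin{proof}
Summing Lemma~\ref{lem:alphabet} over the rows of $R$, as in Theorem~\ref{thm:sos}, gives
\[ \langle f,H_vf\rangle\ge-q\sum_{i<j}R_{ij}^2\Inf_{ij}[f]. \]
The proof of Lemma~\ref{lem:euclidean} goes through with $[q]$ in place of $\{0,1\}$, taking the triangle inequality from Lemma~\ref{lem:alphabet}. The proof of Theorem~\ref{thm:criterion} therefore yields $H_v\succeq-540qH_w$, which is the criterion with $K=2(1+540q)$. The remaining proofs involve the Hamiltonians only through this criterion.
\end{proof}

\end{document}
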